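\documentclass[11pt]{amsart}
\usepackage{amssymb,url,mathpazo}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\I}{\mathbb I}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\dH}{d_{\mathcal H}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\holim}{holim}

\begin{document}

\title[Symmetric products of the line]{Symmetric products of the line:\\ the embedding dimension}
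\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the least dimension of a Euclidean space containing a bi-Lipschitz, or a topological, copy of the $n$th symmetric product of the line is $4n/3+O(1)$. For $n\ge 11$ our upper and lower bounds differ by at most three. We also prove that $n+1$ dimensions suffice exactly when $n\le 6$, which answers a question of Borsuk and Ulam.
\end{abstract}

\maketitle

\section{Introduction}

For a metric space $X$, write $X^{(n)}$ for the family of nonempty subsets of $X$ with at most $n$ elements, metrized by the Hausdorff distance $\dH$. These \emph{symmetric products} were introduced in 1931 by Borsuk and Ulam~\cite{BU}. Having found that $[0,1]^{(n)}$ is too large for $\R^n$ once $n\ge4$, they asked whether it always embeds into $\R^{n+1}$. Low-dimensional cases are treated in~\cite{AMS,BIY,Sch}.

The metric version of the problem concerns bi-Lipschitz embeddings. Borovikova and Ibragimov~\cite{BI} identified $\R^{(3)}$ with $\R^3$ in this category. Kovalev~\cite{Ko} embedded $\R^{(n)}$ into a space of dimension $2\lfloor (e-1)\,n!\rfloor$ and recorded $n+1$ as the conjectural value. His results on retractions have since been extended much further~\cite{Ko2}, but we know of no later work on the dimension. Generic projections typically reduce such bounds to about twice the dimension of the space (see~\cite{BT} for quotients by finite groups); in our case general position and Lemma~\ref{pl} give $2n-1$. Weber's embedding theorem~\cite{We} applies only in dimensions above roughly $3n/2$. The true answer lies below this range.

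\begin{theorem}\label{upper}
If $3m\ge 4n+5$ and $m\ge n+6$, then $\R^{(n)}$ admits a bi-Lipschitz embedding into $\R^m$. In particular, for $n\ge 11$ one can take $m=\lfloor (4n+7)/3\rfloor$.
\end{theorem}

For $n\ge 11$ this is within three of the best possible dimension, even if the metric is disregarded.

\begin{theorem}\label{lower}
If there is a continuous injection $[0,1]^{(n)}\to\R^m$, then $m\ge \lfloor (4n-1)/3\rfloor$.
\end{theorem}

The lower bound equals $n+1$ for $n=4,5,6$ and exceeds $n+1$ from then on. In these three cases it is attained.

\begin{theorem}\label{small}
For $n\le 6$ the space $\R^{(n)}$ admits a bi-Lipschitz embedding into $\R^{n+1}$.
\end{theorem}

Together, the last two theorems settle both forms of the Borsuk--Ulam question.

\begin{corollary}
The space $[0,1]^{(n)}$ embeds topologically into $\R^{n+1}$ if and only if $n\le 6$. The same is true of bi-Lipschitz embeddings of $\R^{(n)}$.
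\end{corollary}

Theorem~\ref{upper} is proved by building the complement of the embedding first. Surgery reduces the problem to realizing the local cohomology of $\R^{(n)}$ by a diagram of Moore spaces (Section~\ref{sec:surgery}). Such a diagram exists stably, and its desuspension meets one quadratic and one cubic obstruction. A combinatorial lemma, which is the source of the ratio $4/3$, shows that both vanish (Sections~\ref{sec:words} and~\ref{sec:desusp}). The argument is not constructive and gives no estimate of the distortion. It also stops short of an exact formula.

\begin{problem}
Does $\R^{(n)}$ admit a bi-Lipschitz embedding into $\R^{\lfloor (4n-1)/3\rfloor}$ for every $n\ge7$?
\end{problem}

\section{Preliminaries: dunce hats}\label{sec:prelim}

Let $\I=[0,1]$ and $n\ge2$. As in~\cite{Sch,AMS,Ko}, we work with the higher-dimensional dunce hat
\[
\I_*^{(n)}=\{A\in \I^{(n)}\colon 0,1\in A\}.
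\]
It is the image of the simplex $\Delta=\{0=x_1\le\dots\le x_n=1\}$ under the map $q(x)=\{x_1,\dots,x_n\}$. For $2\le p\le n$ the $p$-point sets form an open cell of dimension $p-2$. The second barycentric subdivision of these cells is a triangulation, for which $q$ is piecewise linear (PL).

\begin{lemma}\label{pl}
If $m>n$ and $\I_*^{(n)}$ has a PL embedding into $S^{m-2}$, then $\R^{(n)}$ admits a bi-Lipschitz embedding into $\R^m$.
\end{lemma}

\begin{proof}
The embedding omits a point, so we may regard it as a PL map $f$ into $\R^{m-2}$. The functions $\dH(q(x),q(y))$ and $\|f(q(x))-f(q(y))\|_\infty$ on $\Delta\times\Delta$ are PL, nonnegative, and have the same zeros. Triangulate $\Delta\times\Delta$ so that both are affine on each simplex. They vanish at the same vertices, so each is bounded by a constant multiple of the other. Thus $f$ is bi-Lipschitz. By~\cite[Corollary 2.5]{Ko}, a bi-Lipschitz embedding of $\I_*^{(n)}$ into $\R^{m-2}$ yields one of $\R^{(n)}$ into $\R^m$.
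\end{proof}

We next describe the local structure of $\I_*^{(n)}$. Let $\cS$ be the category of the sets $[p]=\{1,\dots,p\}$, $p\ge1$, and nondecreasing surjections. A morphism $[a]\to[p]$ is the same as a composition $(a_1,\dots,a_p)$ of $a$ into $p$ positive parts. An $a$-point set close to a given $p$-point set $A$ splits into $p$ clusters, whose cardinalities form such a composition. Hence a small conical neighborhood of $A$ is a union of open cells, with one cell of dimension $a-2$ for each composition of each $a\le n$.

The coboundary of a cell is the alternating sum of the cells obtained by doubling one of its $a$ points. Let $\cQ$ be the complex with basis $x,x^2,x^3,\dots$, where $x^a$ has degree $a$, and
\begin{equation}\label{Q}
\delta x^a=x^{a+1}\ \text{ for odd } a,\qquad \delta x^a=0\ \text{ for even } a .
\end{equation}
Up to a shift by two, the local cohomology at $A$ is then computed by $\cQ^{\otimes p}$ with the terms of degree greater than $n$ deleted. For $p=1$ this is the augmented cochain complex of $\I_*^{(n)}$ itself. Since $\cQ$ is contractible, the truncated complex has cohomology only in its top degree. We denote this group by $\cH_n(p)$. Merging of clusters makes $\cH_n$ a covariant functor on $\cS$.

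\section{The lower bound and low dimensions}

The obstruction behind Theorem~\ref{lower} is a van Kampen--Flores complex in one of the links. We detect it by imposing an extra odd equation in the Borsuk--Ulam theorem, in the spirit of~\cite{BFZ}.

\begin{proof}[Proof of Theorem~\ref{lower}]
We may replace $[0,1]$ by a longer interval. Let $j=\lfloor (n-1)/3\rfloor$ and $p=n-j\ge 2j+1$. Let $Y$ be the set of vectors in $\R^{2j+1}$ whose median is zero. Projection along $(1,\dots,1)$ is a homogeneous odd homeomorphism of $Y$ onto $\R^{2j}$. Therefore the set of $(x,y)\in\R^p\times Y$ with maximum norm $1/4$ is a sphere of dimension $n+j-1$ with the antipodal involution. For $(x,y)$ in this sphere put
\[
A(x,y)=\{i+x_i\colon 1\le i\le p\}\cup\{i+x_i+y_i^+\colon 1\le i\le 2j+1\},
\]
where $y_i^+=\max(y_i,0)$. At most $j$ of the $y_i$ are positive, so $A(x,y)$ has at most $n$ points. This set depends continuously on $(x,y)$ and determines both $x$ and $y^+$. Hence $A(x,y)\ne A(-x,-y)$. By the Borsuk--Ulam theorem, $m\ge n+j=\lfloor(4n-1)/3\rfloor$.
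\end{proof}

For $n=6$ the ambient sphere can be written down directly.

\begin{proof}[Proof of Theorem~\ref{small}]
Let $J_k$ be the space of strings of at most $k$ positive numbers, that is, $[0,\infty)^k$ with zero entries deleted. Listing the gaps of a set identifies $J_k$ with the cone over $\I_*^{(k+1)}$. The space $J_2$ is a quadrant with its two sides glued, hence a plane. Define $f\colon J_2\times J_2\times\R\to J_5$ by concatenation:
\[
f(u,v,t)=u\,v\,t\ \text{ if } t\ge0,\qquad f(u,v,t)=\abs{t}\,u\,v\ \text{ if } t\le0 .
\]
On strings of sum one, $f$ is a map $S^4\to\I_*^{(6)}$ that takes each open cell linearly onto an open cell. Attach a $5$-ball to $\I_*^{(6)}$ along this map and call the result $M$.

For $2\le p\le6$, let $L_p\subset M_p$ be the links in $\I_*^{(6)}\subset M$ of the cell of $p$-point sets. Put $L_1=\I_*^{(6)}$ and $M_1=M$. The cells of $L_p$ correspond to compositions $(a_1,\dots,a_p)$ with sum in $(p,6]$. The link $M_p$ is obtained by attaching to $L_p$ one $(6-p)$-ball for each preimage under $f$ of a string of length $p-1$. The number of these balls is the coefficient of $z^{p-1}$ in
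\[
(1+z+z^2)^2(1+2z)=1+4z+7z^2+8z^3+5z^4+2z^5 .
\]
We show by downward induction that every $M_p$ is a PL sphere. At each step the induction hypothesis says that $M_p$ is a closed PL manifold.

The link $M_6$ has two points. The link $L_5$ has five points, indexed by the position of the vanishing gap. They are joined in $M_5$ by the arcs $12$, $34$ (from $t>0$), $23$, $45$ (from $t<0$), and $51$ (from $t=0$). So $M_5$ is a circle. The surface $M_4$ is connected and has Euler characteristic $4-10+8=2$.

Let $p=3$ or $2$. In each composition find the first entry that is at most $2$, and pair the compositions that differ by changing this entry from $1$ to $2$. The unpaired cells of $L_p$ are the vertex $(2,1,\dots,1)$ and some cells of top dimension. Delete the latter. The smaller member of a pair is a face of the larger one with multiplicity one. Its other cofaces of the next dimension are deleted cells or smaller members of other pairs. Removing the pairs in order of decreasing dimension therefore collapses the remaining complex to a point, and its regular neighborhood in $M_p$ is a ball. The closed complement of that ball is a regular neighborhood of a graph, dual to the attached balls and the deleted cells. Its boundary is a sphere of dimension at least two, so the graph is a tree and $M_p$ is a sphere.

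Finally, $\I_*^{(6)}$ is acyclic by~\eqref{Q} and simply connected, since its $2$-skeleton is the usual dunce hat. Thus $M$ is a homotopy $5$-sphere, and is PL homeomorphic to $S^5$ by the Poincar\'e conjecture in dimension five.

For $2\le n\le 6$ and $p=7-n$, the cells $(a,1,\dots,1)$ form a copy of $\I_*^{(n)}$ in $M_p=S^{n-1}$. Lemma~\ref{pl} applies. The case $n=1$ is trivial.
\end{proof}

\section{Embeddings from local complements}\label{sec:surgery}

Let $K$ be a finite simplicial complex of dimension $d$. We count the empty set as a simplex of dimension $-1$. For a simplex $\sigma$, let $C^*(\sigma)$ be the cochain complex spanned by the simplices containing $\sigma$. Note that $C^*(\tau)\subset C^*(\sigma)$ when $\tau\supset\sigma$.

The next lemma is a version of the Browder--Casson--Sullivan--Wall embedding theorem; see~\cite[Chapter 11]{Wa}, and~\cite{Wei} for the stratified point of view. It is derived from Wall's $\pi$--$\pi$ theorem~\cite[Theorem 3.3]{Wa}, which we use in the following form. \emph{Consider a degree one normal map $(B;\dot B,W)\to(Z;\dot Z,Y)$ from a compact PL triad to a finite Poincar\'e triad of dimension at least $6$, with $Y$ and $Z$ simply connected. If it is a simple homotopy equivalence on $(\dot B,\partial \dot B)$, then it is normally cobordant, relative to $\dot B$, to a homotopy equivalence of triads.}

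\begin{lemma}\label{surgery}
Suppose that each $C^*(\sigma)$ has cohomology only in degree $d$, and let $c\ge6$. Suppose that $\sigma\mapsto X(\sigma)$ is a contravariant functor to simply connected finite complexes, such that the reduced homology of $X(\sigma)$ lies in degree $c-1$ and is naturally isomorphic to $H^d(C^*(\sigma))$. Then $K$ has a PL embedding into $S^{d+c}$.
\end{lemma}

\begin{proof}
\emph{Step 1: a homotopy model.} Let $K_\sigma$ be the order complex of $\{\tau\colon\tau\supset\sigma\}$, that is, the dual cone of $\sigma$. Put $Y_\sigma=\hocolim_{\tau\supset\sigma}X(\tau)\simeq X(\sigma)$, and let $Z_\sigma$ be the mapping cylinder of $Y_\sigma\to K_\sigma$. It is contractible. Define $\dot K_\sigma$, $\dot Y_\sigma$, $\dot Z_\sigma$ in the same way using $\tau\supsetneq\sigma$, and let $\partial Z_\sigma=\dot Z_\sigma\cup Y_\sigma$. The map $\dot Y_\sigma\to\dot Z_\sigma$ is $2$-connected because the spaces $X(\tau)$ are simply connected. Hence $\partial Z_\sigma$ is simply connected.

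Up to a shift by $c$, the homology of $(Z_\sigma,\partial Z_\sigma)$ is that of $(K_\sigma,\dot K_\sigma)$ with coefficients in the system $\tau\mapsto H^d(C^*(\tau))$. Resolve this system by the complexes $C^*(\tau)$. A generator $\rho$ occurs in $C^*(\tau)$ exactly when $\tau\subset\rho$, so it contributes the relative homology of the intervals $([\sigma,\rho],(\sigma,\rho])$ in the face poset. This vanishes unless $\rho=\sigma$. Therefore $H_*(Z_\sigma,\partial Z_\sigma)$ is a single copy of $\Z$, in degree $d+c-\dim\sigma$, and $\partial Z_\sigma$ is a homotopy sphere. The generator is represented by $\sigma$. Its boundary is given by $\delta\sigma$, so it is the signed sum of the generators for the simplices $\tau\supset\sigma$ of the next dimension.

\emph{Step 2: surgery.} Choose a homotopy equivalence from a PL ball of dimension $d+c+1$ and its boundary to $(Z_\varnothing,\partial Z_\varnothing)$. Give the faces $Z_\sigma$, $Y_\sigma$ collars and make the map transverse to them. Their preimages are manifolds $B_\sigma$, $W_\sigma$ with
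\[
\dim B_\sigma=d+c-\dim\sigma\ge6,\qquad \partial B_\sigma=\dot B_\sigma\cup W_\sigma,\qquad \dot B_\sigma=\bigcup_{\tau\supsetneq\sigma}B_\tau .
\]
They inherit compatible stable framings from the ball. By the boundary formula of Step 1, each map $B_\sigma\to Z_\sigma$ has degree one.

We make the maps $(B_\sigma,W_\sigma)\to(Z_\sigma,Y_\sigma)$ into homotopy equivalences, in order of decreasing $\dim\sigma$. When $\sigma$ is reached, $(\dot B_\sigma,\partial\dot B_\sigma)\to(\dot Z_\sigma,\dot Y_\sigma)$ is already a homotopy equivalence. It is simple, being glued from equivalences of simply connected spaces. Thus $(\dot Z_\sigma,\dot Y_\sigma)$ is a Poincar\'e pair. Since $\partial Z_\sigma$ is a homotopy sphere, the five lemma gives Poincar\'e duality for the complementary pair $(Y_\sigma,\dot Y_\sigma)$; integer coefficients suffice as $Y_\sigma$ is simply connected. So $(Z_\sigma;\dot Z_\sigma,Y_\sigma)$ is a Poincar\'e triad and the $\pi$--$\pi$ theorem applies. Before proceeding, we glue the resulting normal cobordism, suitably thickened, onto each block that has $B_\sigma$ as a face.

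\emph{Step 3: coning.} Now each $B_\sigma$ is contractible with simply connected boundary, hence a PL ball by the $h$-cobordism theorem. If the cones $K_\tau$ are compatibly embedded in $B_\tau$ for $\tau\supsetneq\sigma$, then $\dot K_\sigma$ is embedded in $\partial B_\sigma$, and coning embeds $K_\sigma$ in $B_\sigma$. At the last step, $\dot K_\varnothing$ lies in $\partial B_\varnothing=S^{d+c}$. This is the barycentric subdivision of $K$.
\end{proof}

\section{The stable complement and words}\label{sec:words}

From now on we work in the $\infty$-categories of pointed spaces and of spectra. A spectrum is \emph{$k$-connective} if its homotopy groups vanish below degree $k$. A \emph{diagram} is a covariant functor on $\cS$, and operations on diagrams are performed objectwise. The diagram $R_a=\Sigma^\infty_+\cS([a],-)$ satisfies $\Map(R_a,F)\simeq F(a)$. We call $\Sigma^eR_a$ a \emph{cell} of dimension $e$.

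For a covariant functor $F$ and a contravariant functor $F'$ from $\cS$ to spectra, both vanishing on large sets, put
\begin{align*}
\|F\|&=\Sigma\cofib\bigl(\hocolim_{p\ge2}F(p)\to F(1)\bigr),\\
\Tot F'&=\Sigma^{-1}\fib\bigl(F'(1)\to\holim_{a\ge2}F'(a)\bigr).
\end{align*}
Passing from an ordered set to its gaps identifies the part $p\ge2$ of $\cS$ with the indexing category of semisimplicial objects. So these are finite constructions, with layers $\Sigma^pF(p)$ and $\Sigma^{-a}F'(a)$ respectively.

Let $T^n$ be the diagram obtained by applying $\Tot$ to the functor that equals $R_a$ for $a\le n$ and zero for $a>n$. It vanishes at $p>n$, and the fiber of $T^n\to T^{n-1}$ is the cell $\Sigma^{-n}R_n$. The cellular chain complex of $T^n(p)$ is the truncation of $\cQ^{\otimes p}$ from Section~\ref{sec:prelim}, with degrees negated. Hence the homology of $T^n$ is the functor $\cH_n$, placed in degree $-n$. Moreover, if $F(p)=0$ for $p>n$, then
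\begin{equation}\label{dual}
\Map(T^{n'},F)\simeq\|F\|\qquad\text{for all } n'\ge n,
\end{equation}
compatibly with the maps $T^{n'+1}\to T^{n'}$.

The obstructions will lie in homotopy orbits of $\|(T^n)^{\wedge r}\|$ for $r=2,3$. A \emph{word} is a sequence $v=(v_1,\dots,v_p)$, $p\ge1$, of vectors in $\Z_{>0}^r$, called letters. Write
\[
(a_1,\dots,a_r)=v_1+\dots+v_p,\qquad \abs{v}=a_1+\dots+a_r,\qquad \mu(v)=\sum_{l=1}^p\min v_l ,
\]
where $\min v_l$ is the smallest entry of $v_l$. A word is the same as an $r$-tuple of morphisms $[a_j]\to[p]$. Composition with morphisms of $\cS$ acts on words through two operations: merging adjacent letters into their sum, and increasing an entry. Neither operation decreases $\mu$ or any $a_j$.

Let $\cW$ be a finite set of words that is the difference of two sets closed under these operations. It defines a functor of $(p;a_1,\dots,a_r)$ with values in pointed sets, a word that leaves $\cW$ being sent to the base point. Take suspension spectra, apply $\Tot$ in each $a_j$ and $\|\cdot\|$ in $p$, and call the result $U(\cW)$. This spectrum has a cell of dimension $p-\abs{v}$ for each $v\in\cW$. The boundary of a cell is the signed sum of its merges and of the increases of its odd entries by one. A subset of $\cW$ that is closed within $\cW$ gives a subcomplex. The symmetric group $S_r$ permutes coordinates, and equivariantly
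\[
\|(T^n)^{\wedge r}\|\simeq U(\cB_n),\qquad \cB_n=\{v\colon a_1,\dots,a_r\le n\}.
\]

Our first lemma is a Koszul property, proved in the usual way.

\begin{lemma}\label{koszul}
If $\cW$ consists of all words with given values of $a_1,\dots,a_r$ and $\mu$, then $U(\cW)$ has homology only in degree $\mu-(a_1+\dots+a_r)$.
\end{lemma}

\begin{proof}
Let $C_\mu$ be the complex spanned by all words with the given $\mu$, graded by length, whose differential is the alternating sum of the merges that preserve $\mu$. It splits according to $(a_1,\dots,a_r)$, so it suffices to show that its homology lies in length $\mu$. This is clear for $\mu=1$.

Let $\mu\ge2$ and $\mathbf 1=(1,\dots,1)$. The words with $\min v_1\ge2$ span a subcomplex, which is identified with $C_{\mu-1}$ by subtracting $\mathbf 1$ from $v_1$. The quotient is a sum of copies of $C_{\mu-1}$ shifted by one, indexed by the letters $v_1$ with $\min v_1=1$. On the copy with $v_1=\mathbf 1$ the connecting homomorphism is the identity up to sign. It is therefore onto, and the homology of $C_\mu$ injects into that of the quotient. Induction completes the proof.
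\end{proof}

The spectra $U(\cB_n)$ do have homology in very low degrees. The point of the next lemma is that low-degree classes do not survive from one truncation to the next.

\begin{lemma}\label{vanish}
Let $A$ be a finite spectrum with an action of $S_r$, whose homology is free abelian and lies in degree zero. Put $V(\cW)=(A\wedge U(\cW))_{hS_r}$. The map $\pi_iV(\cW')\to\pi_iV(\cW)$ is zero in each of the following cases.
\begin{enumerate}
\item[(a)] $r=2$, $\cW=\{\abs{v}\le w\}$, $\cW'=\{\abs{v}\le w+1\}$, and $3i<-2w$.
\item[(b)] $r=3$, $\cW=\cB_n$, $\cW'=\cB_{n+1}$, and $2i<-5n-2$, provided that $H_0(A)$ is a free $\Z[H]$-module for each subgroup $H\subset S_3$ of order two.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (b) put $w=3n$. Filter $\cW$ and $\cW'$ by $\mu$, using subscripts to indicate the allowed values of $\mu$. By Lemma~\ref{koszul}, $V(\cW_{\ge\mu})$ is $(\mu-w)$-connective. We will prove the following claim.

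\smallskip
\emph{The spectrum $V(\cW'_\mu)$ has a cell structure in which every cell of dimension at most $i$ has dimension less than $\mu-w$.}
\smallskip

The claim implies the lemma. Indeed, these cell structures assemble into one on $V(\cW')$, with the $V(\cW'_{\ge\mu})$ as subcomplexes. Construct a null-homotopy of the map on the $i$-skeleton one cell at a time, in order of decreasing $\mu$, keeping the cells of filtration $\mu$ inside $V(\cW_{\ge\mu})$. The obstruction for such a cell of dimension $e<\mu-w$ lies in $\pi_eV(\cW_{\ge\mu})=0$.

The claim is vacuous if $\mu>w+i$, so assume $\mu\le w+i$. Set $h=-2\mu$ in case (a) and $h=-2n-2-\mu$ in case (b). The hypothesis on $i$ gives $h>i$. It suffices to build $V(\cW'_\mu)$ from cells of dimension less than $\mu-w$ or at least $h$.

The \emph{type} of a word is the sequence of pairs $(\min v_l,I_l)$, where $I_l$ is the set of coordinates at which $v_l$ attains its minimum. Within $\cW'_\mu$, a merge lowers $p$, while an increase of an entry either preserves the type or lowers $\sum\abs{I_l}$. So $V(\cW'_\mu)$ is a finite extension of spectra $(A\wedge U(\cT))_{hH}$, where $\cT$ consists of the words in $\cW'_\mu$ of one type and $H\subset S_r$ is the stabilizer of that type.

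Suppose first that every $I_l$ contains all coordinates. Then $\cT$ is at most one word, of dimension $p-r\mu$. This is at least $h$; in case (b) we use that $\mu=a_1\le n+1$. The homotopy orbits are then $h$-connective.

Otherwise $H$ is trivial in case (a) and has order at most two in case (b). Either way $H_0(A)$ is free over $\Z[H]$, so the homology of $(A\wedge U(\cT))_{hH}$ is a sum of copies of $H_*(U(\cT))$. It remains to show that $H_*(U(\cT))$ is free and lies in the asserted degrees.

The chain complex of $U(\cT)$ is a truncated tensor product, with one factor for each entry of each letter. With $b=\min v_l$, that factor is either $\Z x^b$ or the subcomplex of $\cQ$ spanned by $x^{b+1},x^{b+2},\dots$. By~\eqref{Q}, each factor is contractible or is the direct sum of its first generator and a contractible complex. Tensor products inherit this property, and truncation adds only free homology in the degree of truncation.

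In case (a) we truncate at $\abs{v}=w+1$, and the first generator has $\abs{v}\le2\mu+p$. So the homology lies in degree $p-w-1$ or in a degree at least $-2\mu$. In case (b) each coordinate is truncated separately at $a_j=n+1$, and the first generator has $a_j\le\mu+p$. By the K\"unneth formula, the homology lies in degree $p-3n-3$ or in degrees at least $p-2(n+1)-(\mu+p)=h$. Since $p\le\mu$, the claim follows.
\end{proof}

\section{Desuspension}\label{sec:desusp}

We recall the Goodwillie tower of the functor $\Gamma=\Sigma^\infty\Omega^\infty$ on spectra; see~\cite{Go} and~\cite[Corollary 1.3 and Theorem 1.5]{AK}. Its stages $P_rE$ begin with $P_1E=E$, and its layers are $D_rE=(E^{\wedge r})_{hS_r}$. If $E$ is $k$-connective with $k\ge1$, the fiber $\Gamma_{>r}E$ of $\Gamma E\to P_rE$ is $(r+1)k$-connective. The diagonal of $\Omega^\infty E$ induces transfers on the layers. In particular, the composite
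\[
\Gamma_{>2}E\to\Gamma E\to\Gamma E\wedge\Gamma E\to E\wedge P_2E
\]
factors naturally through the transfer $D_3E\to E\wedge D_2E$. Let $\Lambda E$ be the fiber of this transfer. Then
\[
\Lambda E=(\partial\wedge E^{\wedge3})_{hS_3},\qquad \partial=\fib\bigl(S^0\to\Sigma^\infty_+\{1,2,3\}\bigr).
\]
The homology of $\partial$ is $\Z^3/(1,1,1)$, in degree $-1$. This module is free over each subgroup of order two, and remains so after twisting by the sign.

The use of this tower to recognize suspension spectra is due to Klein~\cite{Kl} in the quadratic range and was developed in general by Heuts~\cite{He}. A cubic obstruction of a similar kind occurs in the work of Arone and Krushkal~\cite{ArK} on embeddings of complexes. We need only the following statement.

\begin{lemma}\label{cubic}
Let $E$ be a $k$-connective spectrum, $k\ge2$, with a section $s$ of $P_2E\to E$. There are a $(k-1)$-connected pointed space $G$, a map $\Sigma^\infty G\to E$ with fiber $\Phi$, and a map $\Phi\to\Lambda E$ whose fiber is $(4k-2)$-connective. The construction is functorial in $(E,s)$ and does not depend on $k$.
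\end{lemma}

\begin{proof}
The section splits $P_2E$ as $E\vee D_2E$. Let $\eta\colon\Gamma E\to D_2E$ be the resulting projection. Its adjoint is a map from $Q=\Omega^\infty E$ to $B=\Omega^\infty D_2E$. Let $G$ be the homotopy fiber of this map.

The graph $Q\to Q\times B$ is a map of fibrations over $B$ that restricts to $G\to Q$ on fibers. Both $\widetilde H_*(B)$ and $H_*(Q,G)$ vanish below degree $2k$. By the Serre spectral sequence, the cofiber of $Q/G\to(Q\times B)/Q$ has no reduced homology below degree $4k$. Furthermore, the map
\[
\Sigma^\infty (Q\times B)/Q\simeq\Gamma D_2E\vee(\Gamma E\wedge\Gamma D_2E)\to D_2E\vee(E\wedge D_2E)
\]
has $4k$-connective fiber. Consequently, we obtain a map with $(4k-2)$-connective fiber
\[
\Sigma^\infty G\to\fib\bigl((\eta,\kappa)\colon\Gamma E\to D_2E\vee(E\wedge D_2E)\bigr).
\]
Here $\kappa$ is the diagonal, followed by $\Gamma E\to E$ on the first factor and by $\eta$ on the second. Taking fibers over $E$ and using $P_2E\simeq E\vee D_2E$, we get a map with $(4k-2)$-connective fiber from $\Phi$ to the fiber of $\kappa\colon\Gamma_{>2}E\to E\wedge D_2E$. This restriction of $\kappa$ is the projection to $D_3E$ followed by the transfer. So its fiber maps to $\Lambda E$, with $4k$-connective fiber $\Gamma_{>3}E$.
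\end{proof}

\begin{lemma}\label{desusp}
If $3m\ge4n+5$ and $m\ge n+6$, then $E=\Sigma^{m-1}T^n$ is the suspension spectrum of a diagram of simply connected finite complexes.
\end{lemma}

\begin{proof}
Put $k=m-n-1\ge5$. The diagram $E$ has one cell $\Sigma^{m-1-a}R_a$ for each $a=1,\dots,n$. It is $k$-connective, and its cells have dimension at most
\begin{equation}\label{range}
m-2\le 4k-2 .
\end{equation}
We also use $E'=\Sigma^{m-1}T^{n+1}$, which is $(k-1)$-connective.

\emph{Step 1: the quadratic obstruction.} The map $P_2E'\to E'$ has a section if the connecting map $E'\to\Sigma D_2E'$ is null. By~\eqref{dual}, this connecting map is an element of
\[
\pi_{m-2}\|D_2E'\|=\pi_{-m}V(\cB_{n+1}),
\]
where $r=2$ and $A=\Sigma^{2-2m}(S^{m-1})^{\wedge2}$. Let $w=2n+2$. By naturality, this element is the image of the corresponding element for $\Sigma^{m-1}T^{w+1}$, which lies in $\pi_{-m}V(\cB_{w+1})$. Since
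\[
\cB_{w+1}\supset\{\abs{v}\le w+1\}\supset\{\abs{v}\le w\}\supset\cB_{n+1}
\]
and $3m>2w$, Lemma~\ref{vanish}(a) shows that it is zero.

Choose a section $s'$ for $E'$. The diagrams $E$ and $P_2E$ vanish at $p>n$, so by~\eqref{dual} maps into them from $E'$ and from $E$ are the same. Hence $s'$ induces a section $s$ for $E$, and $E'\to E$ becomes a map of pairs $(E',s')\to(E,s)$.

\emph{Step 2: the cubic obstruction.} Apply Lemma~\ref{cubic} objectwise to both pairs, writing $G$ and $\Phi$ for the diagrams associated with $(E,s)$. The composite $E\to\Sigma\Phi\to\Sigma\Lambda E$ is an element of
\[
\pi_{m-2}\|\Lambda E\|=\pi_{2-2m}V(\cB_n),
\]
where now $r=3$ and $A=\Sigma^{4-3m}\,\partial\wedge(S^{m-1})^{\wedge3}$. By functoriality it comes from $\pi_{2-2m}V(\cB_{n+1})$. Since $4m>5n+6$, it vanishes by Lemma~\ref{vanish}(b). Thus $E\to\Sigma\Phi$ factors through a $(4k-1)$-connective diagram, and is null by~\eqref{range}. We obtain a section $\sigma\colon E\to\Sigma^\infty G$ and a splitting $\Sigma^\infty G\simeq E\vee\Phi$. Note that $\Phi$ is $(3k-1)$-connective, because $\Lambda E$ is.

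\emph{Step 3: desuspending the cells.} Let $E_a\subset E$ be built from the cells with indices $a+1,\dots,n$, so that $E_n=0$ and $E_0=E$. By downward induction we construct diagrams $X_a$ of simply connected finite complexes, in fact $(k-1)$-connected, with maps $X_a\to G$ that stabilize to the restrictions $\sigma|E_a$. Start with $X_n=*$.

Given $X_a$ with $a\ge1$, put $e=m-1-a$. The extension of $\sigma$ from $E_a$ to $E_{a-1}$ is described by an element of the stable homotopy group $\pi_e^s(G(a),X_a(a))$. Stably,
\[
G(a)/X_a(a)\simeq S^e\vee\Phi(a).
\]
So the pair $(G(a),X_a(a))$ is $(\nu-1)$-connected, where $\nu=\min(e,3k-1)\ge k$. The Blakers--Massey and Freudenthal theorems show that
\[
\pi_j(G(a),X_a(a))\to\pi_j^s(G(a),X_a(a))
\]
is onto for $j\le\nu+k-1$. This range includes $j=e$ by~\eqref{range}. Lift our element to $\pi_e(G(a),X_a(a))$ and use the lift to attach $D^e\wedge\cS([a],-)_+$ to $X_a$, extending the map to $G$. The result is $X_{a-1}$. In the end $\Sigma^\infty X_0\simeq E$.
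\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
We may assume $n\ge2$. Let $X$ be the diagram given by Lemma~\ref{desusp}, and let $c=m-n$. The reduced homology of $X$ is the functor $\cH_n$, placed in degree $c-1$.

Let $K$ be the triangulation of $\I_*^{(n)}$ from Section~\ref{sec:prelim}, so that $d=n-2$. For a simplex $\sigma$, let $p(\sigma)$ be the cardinality of the sets in its interior, and put $p(\varnothing)=1$. If $\sigma\subset\tau$, the merging of points as we pass from the interior of $\tau$ to that of $\sigma$ defines a morphism $[p(\tau)]\to[p(\sigma)]$. This makes $p$ a contravariant functor to $\cS$.

The complex $C^*(\sigma)$ computes the local cohomology of $K$ at an interior point of $\sigma$, or the reduced cohomology of $K$ if $\sigma=\varnothing$. By Section~\ref{sec:prelim}, its cohomology lies in degree $d$ and equals $\cH_n(p(\sigma))$. The identification sends a $d$-simplex, oriented as the top cell, to the composition that records its clusters, so it is natural in $\sigma$. Lemma~\ref{surgery}, applied to $\sigma\mapsto X(p(\sigma))$, gives a PL embedding of $\I_*^{(n)}$ into $S^{d+c}=S^{m-2}$. By Lemma~\ref{pl}, $\R^{(n)}$ admits a bi-Lipschitz embedding into $\R^m$.
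\end{proof}

\end{document}
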